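\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{OP}[Lemma]{Open Problem}
\newenvironment{proof}{\noindent{\bf Proof.}}{\ \ \rule{1ex}{1ex}\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\LCP}{\mathrm{LCP}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\bt}{\mathbf{t}}
\begin{document}

\title{On the Largest Common Suborder of Random Two-Dimensional Partial Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The largest set on which two independent random two-dimensional partial orders on $n$ elements coincide is known to have size of order $n^{1/3}$. We prove the conjecture of Aldous and Brightwell that this size is asymptotic to $c_0n^{1/3}$ for a constant $c_0$, and we show $1.58<c_0<2.67$. We also prove that the longest common pattern of two random permutations has length asymptotic to $c_0n^{2/3}$, with the same constant. The proof uses modular decomposition and coarse-graining to reach an optimization problem on a sparse random graph. The value of $c_0$ remains unknown.
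\end{abstract}

\section{Introduction}
Put two independent random structures of the same kind on the label set $[n]=\{1,\ldots,n\}$, and look for a largest set of labels on which they induce the same substructure. Aldous (\cite{aldous-OP} and \cite[section 4.1]{aldous}) lists four instances of this {\em largest common substructure} problem. For graphs it is the largest clique problem. For linear orders it is the {\em longest increasing subsequence} (LIS) problem, whose answer is asymptotic to $2n^{1/2}$ \cite{romik}. For leaf-labeled binary trees the answer lies between orders $n^{0.446}$ and $n^{1/2-\eps}$ \cite{aldous,khezeli,BS}. This paper is about the fourth instance, partial orders.

Take independent uniform points $(x_i,y_i)$, $i\in[n]$, in the unit square, and write $i\prec j$ if $x_i<x_j$ and $y_i<y_j$. This is the {\em random two-dimensional partial order}. Let $\prec'$ be an independent copy, made from points $(x'_i,y'_i)$. Call $I\subseteq[n]$ {\em common} if $\prec$ and $\prec'$ coincide on $I$. Our question is
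\begin{quote}
How large is $\kappa_n$, the maximum size of a common set?
\end{quote}
The earlier results that we know of are these.
\begin{itemize}
\item The order of magnitude is $n^{1/3}$ \cite{aldous-OP,aldous}.
\item Aldous and Brightwell \cite{AB} outline proofs that the limit points of $n^{-1/3}\Ex\kappa_n$ lie in $[0.728,3.85]$. They conjecture that $n^{-1/3}\kappa_n$ converges to a constant, in probability and in mean. The problem appears in Aldous's 2003 list \cite{aldous-OP}.
\item There is an unlabeled analog. A {\em common pattern} of two permutations is a pair of order-isomorphic subsequences, one from each. For two independent uniform permutations of $[n]$, the maximum length $\LCP_n$ of a common pattern has order $n^{2/3}$ \cite{EGR}.
\end{itemize}
We prove the conjecture, and find that the same constant governs the unlabeled problem.

\begin{Theorem}\label{T:1}
There is a constant $c_0$, with $4^{1/3}\le c_0<2.67$, such that $n^{-1/3}\kappa_n\to c_0$ in probability and in mean. The largest set that is an antichain in both orders has the same asymptotic size.
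\end{Theorem}

\begin{Theorem}\label{T:2}
$n^{-2/3}\LCP_n\to c_0$ in probability and in mean.
\end{Theorem}

Our argument does not answer
\begin{OP}\label{OP:1}
Find $c_0$.
\end{OP}

\subsection{Background heuristics and related methodology}
One way for $I$ to be common is that the points $(x_i,x'_i)$, $i\in I$, form a chain in one square while the points $(y_i,y'_i)$, $i \in I$, form a chain in a second square. Call such a set a {\em double chain}. The mean number of double chains of size $j$ is $\binom nj/(j!)^2$, which suggests the order $n^{1/3}$.

For the LIS one gets a limit constant by joining chains in $N$ subsquares along the diagonal. If we do that in both squares, we get $N^2$ subproblems with about $n/N^4$ points each. Subproblems sharing a subsquare interfere with each other, and keeping only $N$ unrelated ones loses a factor $N^{1/3}$. So we keep all of them, and take $N$ to be a small multiple of $n^{1/3}$. Subsquares then become the vertices of a sparse random bipartite graph, and points become its edges.

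\paragraph{Related methodology.}
We therefore need a limit constant for an optimization problem on a sparse random graph. The usual tool is interpolation \cite{BGT}, which requires a convexity property that we do not have. The statement we need, Proposition \ref{P:conv}, belongs to the circle of convergence conjectures in \cite{HLS,BBS}, and \cite{BBS} treats such questions under a second moment condition. Here it serves as a tool. We know no published proof to quote, so we give one in section \ref{sec:conv}.

That proof borrows several ideas. Counting graphs by their neighborhood statistics comes from Bordenave and Caputo \cite{BC} and is related to Bowen's $f$-invariant \cite{bowen}. Inequality (\ref{star}) is a form of the star--edge inequality of Backhausz and Szegedy \cite{BSz}. Our rewiring estimate imitates Marton's coupling \cite{marton}. Transferring properties from a planted model goes back to Achlioptas and Coja-Oghlan \cite{AC}. Following Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ}, we analyze the planted model by combining the Aizenman--Sims--Starr scheme \cite{ASS} with Montanari's pinning lemma \cite{montanari}. The notion of endogeny is from Aldous and Bandyopadhyay \cite{ABan}.

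\subsection{Outline proof of Theorem \ref{T:1}}
We first show that the largest double chain has size $(c_0+o(1))n^{1/3}$. Each of its two chains nearly follows a staircase of boxes. There are few staircases, and none does better than the diagonal one, to which Proposition \ref{P:conv} applies. The same argument proves Theorem \ref{T:2}.

A general common set is built recursively from three kinds of double chain. A counting argument shows that, after a small fraction of its elements is discarded, only a bounded number of double chains remain, and they use disjoint ranges of each coordinate. By H\"older's inequality they are together no larger than one optimal double chain.

\section{Preliminaries}
We write ``w.h.p.'' for ``with probability tending to $1$''. The constant $C$ may change from line to line.

\subsection{The structure of a common set}
The coordinates $x,y,x',y'$ give four independent uniform linear orders on $[n]$. Call $I$ {\em pure} if one of the following holds on $I$:
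\begin{enumerate}
\item $x$ and $x'$ give the same order, and so do $y$ and $y'$;
\item $x$ and $y'$ give the same order, and so do $y$ and $x'$;
\item $x$ and $-y$ give the same order, and so do $x'$ and $-y'$.
\end{enumerate}
Pure sets are common. Type 1 sets are the double chains, and type 3 sets are the common antichains. The three types are exchanged by symmetries of $[0,1]^4$.

\begin{Lemma}\label{L:tree}
A common set $I$ is the leaf-set of a rooted tree, each internal vertex having at least two children, such that

(i) the leaves below any vertex form an interval of $I$ in each of the four orders;

(ii) for each internal vertex, any set consisting of one leaf below each child is pure.
\end{Lemma}
\begin{proof}
A {\em module} of a graph is a nonempty set of vertices all having the same neighbors outside the set. It is {\em strong} if it is nested with or disjoint from every other module. The strong modules form a tree, which is the same for a graph and its complement. We use the following results of Gallai \cite{gallai}. At each internal vertex, the graph induced by representatives of the children is complete, empty or prime (that is, without nontrivial modules). In any transitive orientation, all edges between two given children point the same way. A prime graph has at most two transitive orientations, and they are reverses of each other.

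Take the tree of the comparability graph of $\prec$ on $I$. The $x$-order is the union of $\prec$ with a transitive orientation of the complementary graph, and the $y$-order is the union of $\prec$ with the reverse orientation. The same is true of $x',y'$. So siblings never interleave in any of the four orders, which gives (i). A set of representatives has type 1 at a complete vertex, type 3 at an empty vertex, and type 1 or 2 at a prime vertex.
\end{proof}

\subsection{A key calculation}
Fix the $x$-order on a set of size $j$. Then
\begin{equation}\label{count}
\mbox{at most $18^jj!$ choices of the other three orders make the set common.}
\end{equation}
Indeed there are at most $6^j$ plane trees as in Lemma \ref{L:tree}. At a vertex with $b$ children, the type and one permutation of the children determine all four orders on the children. There are fewer than $j$ internal vertices, and $\prod b!\le j!$ because $\sum(b-1)=j-1$. This proves (\ref{count}). Writing $k=n^{1/3}$, we deduce
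\begin{equation}\label{tail}
\Pr(\kappa_n\ge j)\le\binom nj\frac{18^j}{(j!)^2}\le(18e^3k^3/j^3)^j .
\end{equation}
So $\kappa_n\le8k$ w.h.p., and $\kappa_n/k$ is uniformly integrable.

The next lemma says that a large common set cannot be assembled from small pieces.

\begin{Lemma}\label{L:small}
For each $\eps>0$ there is $\gamma\in(0,\eps)$ such that, for each fixed $s_0$, w.h.p.\ no common set of size at least $\eps k$ has a partition of either of these kinds:

(a) each part has size in $[2,\gamma k]$ and is an interval in all four orders;

(b) there are at most $s_0$ parts, and each has size at most $\gamma k$ and is a union of at most two intervals in each order.
\end{Lemma}
\begin{proof}
Fix a set of size $j\in[\eps k,8k]$ and its $x$-order. We count the choices of the other orders, writing $j_1,\ldots,j_s$ for the sizes of the parts.

In case (a) there are at most $2^j$ partitions. Apply (\ref{count}) to each part and to a set of representatives. This gives at most $18^{2j}s!\prod j_i!$ choices for each partition, and
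\[ s!\prod_i j_i!\le\prod_i(j^{1/j_i}j_i)^{j_i}\le(2\gamma k)^j \]
for large $n$. For the last step, treat $2\le j_i\le k^{1/4}$ and $j_i>k^{1/4}$ separately.

In case (b) the number of ways to lay out the parts in the four orders is polynomial in $j$, and each layout gives at most $\prod18^{j_i}j_i!\le(18\gamma k)^j$ choices.

In both cases the expected number of such sets is at most $\binom nj(C\gamma k)^j/(j!)^3\le(C\gamma/\eps^4)^j$ for large $n$, with absolute constants $C$. Take $\gamma$ small and sum over $j$.
\end{proof}

\subsection{Two tools}\label{sec:tools}
The first is Talagrand's inequality \cite[section 7.7]{AS}. Let $D$ be a function of independent variables which changes by at most $1$ when one variable is changed. Suppose that, whenever $D\ge b$, the values of some $2b$ variables certify this. Then
\begin{equation}\label{tal}
\Pr(D\le a)\,\Pr(D\ge b)\le\exp\left(-\frac{(b-a)^2}{8b}\right),\qquad a<b .
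\end{equation}

For the second, fix $d\ge2$. Take an even number $N$ of vertices, each with $d$ half-edges. A {\em graph} is a perfect matching $h\leftrightarrow h'$ of the half-edges. Each half-edge also carries a {\em mark} from a fixed finite set. Let $Q$ be the law of the marked graph $G$ in which the matching is uniform and, independently, the $d$-tuples of marks at the vertices are i.i.d.\ with a fixed exchangeable law $\lambda$. Given {\em spins} $\sigma_h\in\{0,1\}$, define
\[ U(G,\sigma)=\sum_vf_v,\qquad M(G)=\max_\sigma U(G,\sigma). \]
Here $f_v$ is the value of a fixed symmetric function $f$ with one argument for each half-edge $h$ at $v$, namely the marks and spins of $h$ and $h'$.

\begin{Proposition}\label{P:conv}
Under $Q$, $M(G)/N$ converges in probability to a constant.
\end{Proposition}

\section{Proof of Theorems \ref{T:1} and \ref{T:2}}

\subsection{The block model}
Take $N$ {\em left boxes} and $N$ {\em right boxes}, each a copy of the unit square. Join each left box to each right box by an independent Poisson$(\rho/N)$ number of {\em links}. Each link has an independent uniform position in each of its two boxes. Let $B(N,\rho)$ be the maximum size of a set of links whose positions in every box form a chain.

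\begin{Lemma}\label{L:block}
$B(N,\rho)/N$ converges in probability to a constant $\phi(\rho)$.
\end{Lemma}
\begin{proof}
Round positions to a $J\times J$ grid, and regard positions in the same row or column as incomparable. This changes $B$ by at most the number of such pairs, which has mean $O(\rho^2N/J)$.

Now take the graph of section \ref{sec:tools} on $2N$ vertices, with $d$ large. Use the marks to make each vertex left or right by a fair coin, to give each half-edge a uniform grid position, and to make each half-edge {\em active} with probability $\sqrt{2\rho/d}$, all independently. Call an edge a link if it joins active half-edges on opposite sides. Call a link {\em chosen} if both its spins are $1$. Let $f_v$ be half the number of chosen links at $v$ if their positions form a chain, and $-d$ otherwise. Dropping all chosen links at a vertex of the latter kind increases $U$. So $M$ is the optimum of the rounded block problem for these links.

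In both models, given the degrees, the links form a uniform bijection between left and right half-edges. The degree frequencies converge to Poisson$(\rho)$ in one model and to Binomial$(d,\rho/d)$ in the other. Two such models whose degree sequences differ by $\delta N$ in $\ell^1$ can be coupled to differ in $O(\delta N)$ links, and each link affects the optimum by at most $1$. Hence we can couple so that $\limsup_N\Ex|B-M|/N$ is arbitrarily small, by taking $d$ and $J$ large. Apply Proposition \ref{P:conv}.
\end{proof}

\subsection{Coarse-graining a double chain}
We treat two random subsets of $[0,1]^2\times[0,1]^2$ together:
\begin{eqnarray*}
\mbox{model 1:}&\{((x_i,x'_i),(y_i,y'_i)):i\in[n]\},&k=n^{1/3};\\
\mbox{model 2:}&\{((x_i,x'_j),(y_i,y'_j)):i,j\in[n]\},&k=n^{2/3}.
\end{eqnarray*}
A double chain is a set of points which is strictly increasing in the first square when suitably listed, and likewise in the second square. Let $D$ be its maximum size. In model 2 a double chain uses each $i$ and each $j$ at most once. It is exactly a common pattern of the permutations defined by the two samples, so $D=\LCP_n$.

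\begin{Proposition}\label{P:double}
The limit $c_0=\lim_{L\to\infty}\phi(L^3)/L$ over integers $L$ exists. In both models $D/k\to c_0$ in probability and in mean.
\end{Proposition}
\begin{proof}
Take rectangles of areas $a_1,a_2,\ldots$ in one of the squares. In either model, the mean number of double chains of size $j$ which project into their union is at most
\begin{equation}\label{rect}
\frac{k^{3j}}{j!}\cdot\frac1{j!}\cdot j!\sum_{j_1+j_2+\cdots=j}\ \prod_s\frac{a_s^{j_s}}{(j_s!)^2}
\ \le\ \frac{k^{3j}\left(\sum_s\sqrt{a_s}\right)^{2j}}{(j!)^3}.
\end{equation}
Taking the whole square shows that $D\le3k$ w.h.p.\ and that $D/k$ is uniformly integrable.

Fix a large integer $L$, and put $N=\lfloor k/L\rfloor$ and $g=1/(NL)$. A {\em staircase} is a sequence of boxes $[u_{s-1},u_s]\times[v_{s-1},v_s]$, $1\le s\le N$, where $u$ and $v$ are nondecreasing sequences of multiples of $g$, running from $0$ to $1$, with $u_s+v_s=2s/N$. There are at most $(2L+1)^N$ staircases. Every box has area at most $N^{-2}$, with equality for the diagonal staircase.

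{\em A fixed pair of staircases.} Fix a staircase in each square, and let $D^*$ be the maximum size of a double chain lying in both. The staircases hold $O(k)$ points on average. So replacing the sample sizes by Poisson$(n)$ variables changes only $o(k)$ of these points on average. In model 2 we do this independently for the two samples.

Consider a box of area $a$ in the first staircase and a box of area $a'$ in the second. In model 1 this pair now holds a Poisson number of uniform points, independently of other pairs, with mean
\[ k^3aa'\le k^3/N^4=(L^3+o(1))/N . \]
In model 2 the pair holds the product of two sets: the points $(x_i,y_i)$ in one rectangle and the points $(x'_j,y'_j)$ in another. Different pairs of boxes give disjoint rectangles, so they are again independent. The two Poisson means are $O(n^{-1/3})$, and their product is $k^3aa'$. We can therefore couple with a Poisson process of mean $k^3aa'$ so that the mean number of discrepancies is $O(1/n)$ for each pair, or $O(N^2/n)=o(k)$ in all.

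So in both models we can couple to have $D^*\le B(N,L^3)+o(k)$, with equality for the diagonal staircases. The error is $o(k)$ in mean, uniformly over staircases. By Lemma \ref{L:block}, the diagonal case gives
\begin{equation}\label{lower}
D/k\ge\phi(L^3)/L-o(1)\quad\mbox{w.h.p.},
\end{equation}
and so $\phi(L^3)/L\le3$. In general the median of $D^*$ is at most $(\phi(L^3)/L+o(1))k$. Applying (\ref{tal}) to the original samples,
\[ \Pr\big(D^*/k\ge\phi(L^3)/L+L^{-1/3}\big)\le2\exp(-kL^{-2/3}/40) \]
for large $n$. For large $L$ this survives a union bound over the $(2L+1)^{2N}$ pairs of staircases.

{\em Points outside the staircases.} Extend a given chain to a monotone curve from $(0,0)$ to $(1,1)$. Take the points where it crosses the lines $u+v=2s/N$, and round $u$ down and $v$ up to multiples of $g$. This defines a staircase. The curve lies in the enlarged boxes $[u_{s-1},u_s+g]\times[v_{s-1}-g,v_s]$. So its part outside the staircase is covered by $2N$ rectangles, determined by the staircase, each of area at most $3/(LN^2)$.

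For these rectangles (\ref{rect}) is at most $(12e^3k^3/(Lj^3))^j$, which is at most $e^{-j}$ when $j=\lceil9kL^{-1/3}\rceil$. This also survives a union bound over staircases. Thus w.h.p.\ every double chain has all but $18kL^{-1/3}$ of its points in some pair of staircases, and
\[ D/k\le\phi(L^3)/L+19L^{-1/3}\quad\mbox{w.h.p.} \]
Together with (\ref{lower}), this proves the Proposition on letting $L\to\infty$.
\end{proof}

Theorem \ref{T:2} is the case of model 2.

\subsection{Bounds on the constant}\label{sec:bounds}
We work in model 1. Every subset of a double chain is a double chain, so for $z>0$
\[ \Ex(1+z)^D\le\sum_j\binom nj\frac{z^j}{(j!)^2}\le\exp(3(zn)^{1/3}). \]
With $z=16$ this gives $c_0\le3\cdot16^{1/3}/\log17<2.67$.

For the lower bound, let $W$ count double chains of size $j=\lfloor(4n)^{1/3}\rfloor$. Suppose two $j$-sets share $i$ elements and both are chains in a given square. The shared elements cut each chain into $i+1$ stretches. Corresponding stretches, of lengths $l$ and $m$, can be interleaved in $\binom{l+m}l$ ways in each coordinate. Since $\sum_{l,m}\binom{l+m}l^2z^{l+m}=(1-4z)^{-1/2}$, the probability that both sets are chains is at most
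\[ p_i=\frac{i!\,((j-i)!)^2}{((2j-i)!)^2}\ [z^{2(j-i)}](1-4z)^{-(i+1)/2}. \]
By Stirling's formula, with $\alpha=i/j$,
\[ \frac{\Ex W^2}{(\Ex W)^2}\le\sum_i\frac{\binom ji\binom{n-j}{j-i}}{\binom nj}(j!)^4p_i^2\le\exp\Big(j\max_{0\le\alpha\le1}\psi(\alpha)+o(j)\Big), \]
where
\[ \psi(\alpha)=-3\alpha-2(1-\alpha)\log(1-\alpha)-4(2-\alpha)\log(1-\tfrac\alpha2)+(4-3\alpha)\log(1-\tfrac{3\alpha}4). \]
We have $\psi(0)=\psi'(0)=0$. Also $\psi''=\frac9{4-3\alpha}-\frac2{1-\alpha}-\frac4{2-\alpha}<0$, because $\frac9{4-3\alpha}\le\frac2{1-\alpha}+\frac1{2-\alpha}$ by Cauchy--Schwarz. So $\psi\le0$ and $\Pr(D\ge j)\ge e^{-o(j)}$. Now (\ref{tal}) gives $c_0\ge4^{1/3}$.

\subsection{Completing the proof of Theorem \ref{T:1}}
Let $k=n^{1/3}$. By Proposition \ref{P:double} and symmetry, the largest pure set of each type has size $(c_0+o(1))k$ w.h.p. This gives the lower bound on $\kappa_n$ and the assertion about antichains.

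Next consider a product $A^1\times\cdots\times A^4\subseteq[0,1]^4$ of volume $a$. The labels whose four coordinates lie in it again carry four independent uniform orders. So w.h.p.
\begin{equation}\label{product}
\mbox{every pure set within the product has size at most }(c_0a^{1/3}+o(1))k .
\end{equation}
This holds simultaneously for all products whose factors are unions of a bounded number of intervals. To see that, enlarge the intervals to have endpoints in an arbitrarily fine fixed grid, which leaves finitely many products.

Fix $\eps$ and take $\gamma$ from Lemma \ref{L:small}. Let $I$ be a common set with $\gamma k<|I|\le8k$, and take its tree from Lemma \ref{L:tree}. Call a vertex {\em heavy} if it has more than $\gamma k/2$ leaves below it, and {\em light} otherwise. The {\em load} of a heavy vertex is the set of leaves below its light children. The loads partition $I$.

Call a heavy vertex {\em special} if its load has size more than $\gamma k/2$, or if it does not have exactly one heavy child. The heavy vertices form a subtree with at most $16/\gamma$ leaves. So there are $O(1/\gamma)$ special vertices, with $O(1/\gamma)$ heavy children in all.

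The other heavy vertices form $O(1/\gamma)$ descending paths. Cut these into $O(1/\gamma)$ segments, each with total load at most $\gamma k$. In each of the four orders the total load of a segment is the difference of two nested intervals. By Lemma \ref{L:small}(b), these loads have at most $\eps k$ elements altogether. By Lemma \ref{L:small}(a), at most $\eps k$ elements lie below those light children of special vertices that are not leaves.

What remains is, for each special vertex $v$, the set $I_v$ of its children that are leaves. This set is pure. In each order the loads of the special vertices form $O(1/\gamma)$ intervals of $I$. So $I_v$ lies within a product $A^1_v\times\cdots\times A^4_v$ of unions of $O(1/\gamma)$ intervals, where for each $i$ the sets $A^i_v$ are disjoint as $v$ varies. By H\"older's inequality the volumes $a_v$ satisfy
\[ \sum_va_v^{1/3}\le\sum_v\big(|A^1_v|\,|A^2_v|\,|A^3_v|\big)^{1/3}\le1 . \]
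From (\ref{product}) we conclude that $\kappa_n\le(c_0+2\eps+o(1))k$ w.h.p. Convergence in mean follows from (\ref{tail}).

\section{Proof of Proposition \ref{P:conv}}\label{sec:conv}
We keep only the notation of section \ref{sec:tools}. Put $u=\limsup\Ex_QM/N$. We start from good spins along a subsequence of sizes, and rewire a few edges to give them the local statistics of a Markov process on the tree. That process can be planted in a graph of any size. We then show that the planted graph is close to $Q$ in relative entropy.

\subsection{Standard facts}
Write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and $H_2(t)$ for the entropy of a coin with bias $t$. Let $\GG$ be the set of perfect matchings. When half-edges are colored, the {\em star} of a vertex is the list of its $d$ colors in uniformly random order, together with the color of the vertex if it has one.

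\paragraph{Concentration.}
Consider a function of independent uniform permutations, matchings or marks, on $O(N)$ elements in all. If one transposition or one change of marks alters it by $O(1)$, then by Azuma's inequality it is sub-Gaussian with variance parameter $O(N)$. This applies to $M$, so it is enough to prove $\liminf\Ex_QM/N\ge u$. By the variational formula for relative entropy it also gives, for any law $P$,
\begin{equation}\label{transport}
\Ex_PM\le\Ex_QM+C\sqrt{N\,\KL(P\|Q)},\qquad C=C(d,f).
\end{equation}

\paragraph{Counting.}
Take a uniform matching, or a uniform bijection between two sets, with $m$ edges whose ends are colored from a fixed finite set. By Stirling's formula, a feasible table $E$ of frequencies of ordered color pairs has probability
\begin{equation}\label{table}
\exp(-mI(E)+O(\log(m+2))),
\end{equation}
where $I(E)$ is the mutual information of the table. At most $e^{NH(S)}$ colorings have star frequencies $S$, and there are polynomially many pairs $(S,E)$. Hence, if a random graph with a coloring $\tau$ has star and edge frequencies converging in probability to $S$ and $E$, then
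\begin{equation}\label{star}
H(\mbox{matching},\tau)\le\log|\GG|+N\big(H(S)-\tfrac d2I(E)\big)+o(N).
\end{equation}

\paragraph{Local limits.}
The {\em $r$-view} from a vertex is the isomorphism type of the tree of non-backtracking paths of length at most $r$, with all decorations. Random decorated graphs have a {\em local limit} if, for each $r$, the frequencies of $r$-views converge in probability to constants, and the fraction of vertices on cycles of length at most $r$ tends to $0$. The second condition is automatic if the matching has relative entropy $O(N)$ with respect to uniform. Indeed a uniform matching has $j$ disjoint cycles of length at most $r$ with probability at most $C^j/j!$.

We will add independent decorations, recolor according to views, cut random edges of given types in given proportions, and rejoin the loose ends uniformly within given classes. After finitely many such {\em local operations} there is again a local limit, which depends only on the original limit. To check this, explore from a uniform vertex. An old edge continues an old neighborhood. A new edge leads to an asymptotically uniform member of its class, far from everything already seen.

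\subsection{Rewiring to a Markov coloring}
Let $A$ be a finite set of colors, and $\nu$ an exchangeable law on $A^d$ with one-dimensional marginal $p>0$. Let $w\ge0$ be a symmetric matrix with $\sum_bw(a,b)p(b)=1$ for all $a$. Write $\MC(\nu,w)$ for the Markov coloring $c$ of the half-edges of the $d$-regular tree whose law on any finite subtree is
\[ \prod_v\nu(c_v)\prod_{\{h,h'\}}w(c_h,c_{h'}). \]
Here $c_v$ is the list of colors at $v$. Each color will determine a mark and a spin, and the marks will have law $\lambda$ under $\nu$.

Say that $\MC(\nu,w)$ is {\em $\eps$-attainable} if, along some sequence $N\to\infty$, it is the local limit of random colored graphs whose underlying marked graphs have relative entropy at most $\eps N+o(N)$ with respect to $Q$.

Given an involution $a\mapsto\bar a$ which preserves $p$, put $w_0(a,b)=1_{(b=\bar a)}/p(a)$. Under $\MC(\nu,w_0)$ the value $f_v$ is a function of $c_v$, and we write $\nu(f)$ for its mean.

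\begin{Lemma}\label{L:markov}
For each $\eps>0$ there is an $\eps$-attainable $\MC(\nu,w_0)$ with $\nu(f)\ge u-\eps$.
\end{Lemma}
\begin{proof}
{\em Step 1: choosing the colors.}
For a pair $(G,\sigma)$, let $t_0(h)$ be the mark and spin of $h$. Let $t_{R+1}(h)$ consist of $t_0(h)$ and the multiset of pairs $(t_0(g),t_R(g'))$, over the other half-edges $g$ at the vertex of $h$. The {\em $R$-color} of $h$ is $(t_R(h),t_R(h'))$, and the involution exchanges the two entries. The {\em $R$-census} is the list of frequencies of stars of $R$-colors. By induction on depth, any rematching which joins each color $a$ to $\bar a$ preserves all $R$-colors (compare \cite{BC}).

Put $\beta=d/\eps$ and
\[ P(G,\sigma)=Q(G)\,e^{\beta U(G,\sigma)}\Big/\sum_{\tilde\sigma}e^{\beta U(G,\tilde\sigma)} . \]
There are $2^{dN}$ spin assignments, so $U\ge M-\eps N$ w.h.p.\ under $P$. Work along a sequence on which $\Ex_QM/N\to u$. Let $R_N\to\infty$ so slowly that there are only $e^{o(N)}$ possible $R_N$-censuses. We can then pick one with probability $e^{-o(N)}$, on which $U\ge(u-\eps-o(1))N$ and the mark frequencies tend to $\lambda$. Let $P'$ be $P$ conditioned on this census, so that $\KL(P'\|P)=o(N)$. Passing to a subsequence, $P'$ has a local limit.

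Let $n_R$ be the number of pairs $(G,\sigma)$ whose $R$-census agrees with the chosen one, and let $P^R$ be the uniform law on them. Since $P(G,\sigma)\le1/|\GG|$, we have $e^{-o(N)}\le n_R/|\GG|\le C^N$. Along a further subsequence the limits $s_R=\lim N^{-1}\log(n_R/|\GG|)$ exist, and they decrease to a finite limit $s_\infty$.

Given $\delta>0$, fix $R$ with $s_R-s_\infty\le\delta$. Let $P^\infty=P^{R'_N}$, where $R'_N\to\infty$ sufficiently slowly. Then $P^\infty$ has the same local limit as $P'$, and
\begin{equation}\label{gap}
\KL(P^\infty\|P^R)=\log(n_R/n_{R'_N})\le\delta N+o(N).
\end{equation}
From now on ``color'' means $R$-color. Let $\nu$ be the limiting star law, and $A$ the set of colors with positive limiting frequency. Then $\nu(f)\ge u-\eps$.

{\em Step 2: the rewiring.}
Fix integers $r$ and $q$. Label each edge with an independent uniform orientation and {\em layer} in $[q]$. The edges in layer $\ell$ whose tail has color $a$ form a {\em class}, which we regard as a bijection from its tails to its heads. Process the layers in increasing order. The {\em shape} of a half-edge in the current layer is the $2r$-view behind it, using only the already processed lower layers, and showing colors and labels. The {\em table} of a bijection counts its edges according to their pairs of shapes.

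For each class in the current layer, sample the table $T$ of an independent uniform bijection. Replace the existing bijection by a uniform choice among the bijections with table $T$ that share the most edges with it. If the old table was $T_0$, this changes $\frac12\|T-T_0\|_1$ edges. Note that $T$ is within $o(N)$ of the product table w.h.p., and that the whole procedure consists of local operations.

We identify the new local limit. Consider a colored and labeled finite subtree $\bt$, of diameter at most $2r$, whose edges lie in different layers. Deleting its highest edge leaves trees $\bt_1$ and $\bt_2$. The number of copies of $\bt_i$ behind a given half-edge is determined by its shape. If the class of that edge has size $m$, the numbers of copies in the output therefore satisfy
\[ \#\bt=\#\bt_1\,\#\bt_2/m+o(N). \]
By induction, the frequency of $\bt$ agrees with that in $\MC(\nu,w_0)$ with independent labels. In that process the layers in an $r$-view are all different with probability $1-O_r(1/q)$. So the limiting law of $r$-views is within $O_r(1/q)$ of the Markov law.

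{\em Step 3: few edges change.}
The limiting fraction of changed edges depends only on the local limit of the input. So we may compute it under $P^\infty$ instead of $P'$. Under $P^R$, given the colors and labels of all half-edges, the classes are independent uniform bijections.

List the classes by increasing layer. Under $P^\infty$, consider the law of each bijection given the colors, the labels and the earlier original bijections. By (\ref{gap}) and the chain rule, the relative entropies of these laws with respect to uniform have expected sum at most $\delta N+o(N)$. The shapes in a class depend only on the conditioning variables and on independent randomness. So (\ref{table}) and the variational formula give
\[ \Ex\sum_{\rm classes}m\,I(T_0/m)\le\delta N+o(N). \]
By the Pinsker and Cauchy--Schwarz inequalities, the mean number of changed edges is at most $\sqrt{d\delta}\,N+o(N)$.

{\em Step 4: the cost in entropy.}
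Let $P''$ be the law of the output $(G,\sigma)$ for input $P'$. Our rule for replacing a bijection commutes with shape-preserving permutations, and these act transitively on the bijections with a given table. So the rule preserves the uniform law. It is thus doubly stochastic, and cannot decrease entropy. The labels add entropy $\frac{dN}2\log(2q)$, and forgetting them removes at most that much. Hence $H(P'')\ge H(P')$.

Also $\log P$ changes by at most $C\beta$ per changed edge, with $C=C(d,f)$. Therefore
\[ \KL(P''\|P)\le\KL(P'\|P)+C\beta\sqrt\delta\,N+o(N)\le\eps N+o(N) \]
if $\delta$ was chosen small enough. The marginal law of $G$ satisfies the same bound with respect to $Q$. The choice of $\delta$ does not involve $r$ or $q$, so a diagonal argument finishes the proof.
\end{proof}

Take $\eps<1$. Cut each edge independently with probability $\eps$, and rematch the loose ends uniformly. This operation preserves $Q$, so it does not increase relative entropy. It shows that
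\begin{equation}\label{soft}
\MC(\nu,w)\mbox{ is $\eps$-attainable, where }w=(1-\eps)w_0+\eps>0 .
\end{equation}
We now fix these $\nu$ and $w$. Until section \ref{sec:end}, constants may depend on them.

\subsection{The planted model}
Fix $t,\theta_0\in(0,1)$. In this section $G$ is a partial matching with $m=tdN/2+O(1)$ edges, and unmatched half-edges are called {\em free}. Let $\theta$ be uniform on $[0,\theta_0]$; it is always regarded as known. A vertex is {\em pinned} with probability $\theta$. Its {\em observation} $y_v$ records whether it is pinned, and shows $c_v$ if so, and only its marks otherwise.

Under the {\em null law} $Q_\theta$, the matching $G$ is uniform and the $y_v$ are i.i.d., with the law induced by $c_v\sim\nu$. Define
\[ Z(G,y)=\sum_c\ \prod_v\nu(c_v|y_v)\prod_{\{h,h'\}\in G}w(c_h,c_{h'})\ e^{-K|\Sigma|^2/N},\qquad\Sigma=\sum_{h\ {\rm matched}}(\delta_{c_h}-p)\in\mathbb R^A, \]
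where $K=2/(td\min p)$. The {\em planted law} of $(G,y,c)$ is proportional to $Q_\theta(G,y)$ times the summand. Under it the law of $(G,c)$ does not depend on $\theta$, and vertices are pinned independently of $(G,c)$. Put $F(N,m)=\Ex\log Z$, the expectation being under the planted law.

The penalty factor keeps the color frequencies in place. Put $E(a,b)=p(a)p(b)w(a,b)$. Edge frequencies $\hat E$ with marginal $\hat p$ satisfy
\[ \textstyle\sum\hat E\log w-I(\hat E)=-\KL(\hat E\|E)+2\KL(\hat p\|p), \]
and $2m\KL(\hat p\|p)\le K|\Sigma|^2/N$ by the chi-square bound. By (\ref{table}), the contribution to $\Ex_{Q_\theta}Z$ from vertex frequencies $\hat\nu$ and edge frequencies $\hat E$ is therefore at most
\[ N^{O(1)}\exp\big(-N\KL(\hat\nu\|\nu)-m\KL(\hat E\|E)\big). \]
Frequencies within $O(N^{-1/2})$ of $(\nu,E)$ contribute at least $N^{-O(1)}$. We draw three conclusions.

First, $\log\Ex_{Q_\theta}Z=O(\log N)$, and so
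\begin{equation}\label{KLF}
\Ex_\theta\,\KL(\mbox{planted law of }(G,y)\,\|\,Q_\theta)=F(N,m)+O(\log N).
\end{equation}
Second, outside an event of planted probability $O(N^{-10})$, the frequencies are within $O(\sqrt{\log N/N})$ of $(\nu,E)$. Call such colorings {\em typical}. Third,
\begin{equation}\label{var}
\mathrm{var}(\log Z\mid\theta)=O(N\log N).
\end{equation}
To see this, note that $\log Z$ is $O(N)$, is invariant under relabeling, and changes by $O(1)$ when an edge or an observation changes. Given $c$, $y$ and $\hat E$, the graph is the image of a fixed graph under a uniform color-preserving permutation of half-edges, so Azuma's inequality applies. Two such conditional laws whose frequencies, including those of the observations, differ by $\delta$ can be coupled after relabeling to differ in $O(\delta N)$ edges and observations. This controls the conditional means.

\paragraph{Pinning.}
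The derivative of $H(c_v|G,y)$ with respect to the pinning probability of another vertex $x$ is at most $-I(c_v;c_x|G,y)$. Summing over $x$ and integrating over $\theta$,
\begin{equation}\label{pin}
\Ex_\theta\sum_{x\ne v}I(c_v;c_x|G,y)\le\theta_0^{-1}d\log|A| .
\end{equation}
Let $\mu_h$ be the posterior law of $c_h$ given $(G,y)$. Let $\pi_N$ be the empirical distribution of $\mu_h$ over free half-edges. By typicality its barycenter tends to $p$.

For any fixed number of uniformly chosen free half-edges, the joint posterior law is within $o(1)$ of $\prod\mu_h$ in probability. Indeed put $e^a_h(c)=1_{(c_h=a)}-\mu_h(a)$. For independent posterior samples $c,\tilde c$, let $R_a$ be the average of $e^a_h(c)e^a_h(\tilde c)$ over free $h$. Write $\langle\cdot\rangle$ for posterior expectation. Then $\langle R_a^2\rangle$ is an average squared covariance, which tends to $0$ by (\ref{pin}) and Pinsker's inequality. The average of $\langle\prod_ie^{a_i}_{h_i}\rangle^2$ over the $h_i$ equals $\langle\prod_iR_{a_i}\rangle\le\langle|R_{a_1}|\rangle$, so it also tends to $0$.

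\paragraph{Adding a patch.}
A {\em patch} is either a new edge joining two free half-edges of $G$, or a finite tree of new vertices, some of whose half-edges are joined to free half-edges of $G$. The old half-edges used are the {\em attachment points}. Put
\begin{equation}\label{z}
z=\sum\ \prod_{{\rm new}\ v}\nu(c_v|y_v)\prod_{\rm new\ edges}w(c_h,c_{h'})\prod_{{\rm attachment\ points}\ h}\mu_h(c_h),
\end{equation}
where the sum is over the colors at new vertices and attachment points.

\begin{Lemma}\label{L:patch}
Fix the form of a patch. Let $(G^+,y^+)$ have the planted law for the enlarged system, conditioned on its new vertices forming such a patch; for a one-edge patch, distinguish a uniform edge instead. Let $(G,y)$ be the rest of the system. The following hold as $N\to\infty$.

(i) The ratio of the values of $\Ex_{Q_\theta}Z$ for the two systems tends to $1$. The law of $(G,y)$ is within $o(1)$ of the planted law in total variation.

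(ii) Up to errors tending to $0$ in probability: given $(G,y)$, the attachment points and new observations have density $z$ with respect to their null law; the posterior law of the new colors is given by the normalized summand of (\ref{z}); and $\pi_N$ is unchanged by the patch.

(iii) $\Ex\log Z(G^+,y^+)=F(N,m)+\Ex[z\log z]+o(1)$, where in the last expectation the $\mu_h$ are independent samples from $\pi_N$ and the new observations have their null law.
\end{Lemma}
\begin{proof}
Under the null law the attachment points are uniform distinct free half-edges. The weight of a coloring of the enlarged system is the old weight, times the new factors $\nu$ and $w$, times the ratio of penalties. That ratio is bounded above and below. For typical $c$ it equals
\[ 1-2K\,\Sigma\cdot\Delta\Sigma/N+O(\log N/N), \]
where $\Delta\Sigma$ is the change in $\Sigma$. Let $W(G,c)$ be the extra weight, summed over new colors and averaged over attachment points and new observations. It is bounded above and below. We claim that $W=1+O(\log N/N)$ for typical $c$.

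Up to an error $O(1/N)$, the attachment points have independent colors, with a law within $O(\sqrt{\log N/N})$ of $p$. Suppose first that this law is exactly $p$, and omit the penalty. Because the patch is a tree, the weights then form a probability distribution in which every half-edge has color law $p$. So $\Delta\Sigma$ has mean zero, and changing the color law at a single attachment point does not change the total mass. All first-order terms therefore vanish, which proves the claim.

The old part has density $W/\Ex W$ with respect to the planted law, and this gives (i). With (\ref{var}) and Cauchy--Schwarz it also gives $\Ex\log Z(G,y)=F(N,m)+o(1)$.

The penalty ratio is $1+o(1)$ on typical colorings, and the old posterior factorizes asymptotically over the attachment points. This gives the first two assertions of (ii). Including one further uniform free half-edge in the factorization gives the third. It also gives $Z(G^+,y^+)/Z(G,y)=z+o(1)$. This ratio is bounded above and below, so (iii) follows.
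\end{proof}

By adding isolated vertices and single edges, we see that bounded changes in $N$ and $m$ do not affect the asymptotic law of $(\theta,\pi_N)$. By (i), each form of patch has asymptotically the same probability under the planted and null laws.

Let $\pi$ be a law on probability vectors, with barycenter $p$, and sample the $\mu_h$ in (\ref{z}) from $\pi$. Let $\EE(\pi)$ be $\Ex[z\log z]$ for a single edge. Let $\VV(\theta,\pi)$ be the same quantity for a single vertex whose half-edges are attached independently with probability $t$. The {\em Bethe functional} is
\[ \BB(\theta,\pi)=\VV(\theta,\pi)-\tfrac{td}2\,\EE(\pi). \]

\paragraph{The associated model on the tree.}
Take a half-edge $o$ in $\MC(\nu,w)$ and the branch behind it, the vertex of $o$ having depth $1$. Make each edge {\em present} independently with probability $t$, and give each vertex its observation. Fix a depth $T$. To each half-edge $h$ pointing from depth $T+1$ toward the root, attach a conditionally independent {\em signal} $\mu_h$ with law $\mu(c_h)\pi(d\mu)/p(c_h)$.

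The {\em data} consist of the cluster of present edges at the root, its observations to depth $T$, and its signals. The posterior law $\mu_o$ of $c_o$ given the data is computed by the recursion
\begin{equation}\label{BP}
\mu_h(a)\ \propto\sum_{c_v:\,c_h=a}\nu(c_v|y_v)\prod_g\Big(\sum_bw(c_g,b)\mu_{g'}(b)\Big),
\end{equation}
where $v$ is the vertex of $h$, and $g$ runs over its other half-edges on present edges. Define
\[ \chi_T=\Ex\sum_xI_{\rm post}(c_o;c_x), \]
where $x$ runs over the vertices of the cluster at depth $T$, and $I_{\rm post}$ is mutual information under the posterior law. Call $\pi$ {\em stable} for $\theta$ if $\mu_o$ has law $\pi$ when $T=1$, and $\chi_T\to0$ as $T\to\infty$.

\begin{Lemma}\label{L:ASS}
$\limsup F(N,m)/N\le\sup\{\BB(\theta,\pi):\theta\le\theta_0,\ \pi\mbox{ stable for }\theta\}$.
\end{Lemma}
\begin{proof}
By Lemma \ref{L:patch}, adding an edge increases $F$ by $\Ex\,\EE(\pi_N)+o(1)$. In a system with $N+1$ vertices, the last vertex has asymptotically Binomial$(d,t)$ degree. It has a loop with probability $O(1/N)$. Given that event, the rest has bounded density with respect to a planted law, so by (\ref{var}) loops change the increment of $F$ by $o(1)$.

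Extend $F$ to real $m$ by linear interpolation. The last vertex takes $td$ edges on average, while $m$ grows by $td/2$. Lemma \ref{L:patch}(iii) therefore gives
\[ F\big(N+1,\tfrac{td}2(N+1)\big)-F\big(N,\tfrac{td}2N\big)=\Ex\,\BB(\theta,\pi_N)+o(1). \]
Choose a subsequence along which these increments approach their limsup and $(\theta,\pi_N)$ converges in law to some $(\theta,\pi)$. Since $\BB$ is bounded and continuous, it suffices to show that $\pi$ is a.s.\ stable.

Let $o$ be a uniform free half-edge of the finite graph. Given $(\theta,\pi_N)$, the law of $\mu_o$ is $\pi_N$. Apply Lemma \ref{L:patch} to the patch formed by the vertices to depth $T$ behind $o$. It shows that the data and posterior law on this patch converge, jointly with $(\theta,\pi_N)$, to those of the tree model. The case $T=1$ gives the fixed point property. The vertices at different depths are distinct, and a fixed fraction of half-edges are free. So (\ref{pin}) gives $\Ex\sum_{T\ge2}\chi_T<\infty$, and $\chi_T\to0$ a.s.
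\end{proof}

\subsection{Exploiting attainability}
The next lemma passes information from one sequence of sizes to all sizes.

\begin{Lemma}\label{L:bethe}
If $\pi$ is stable for $\theta$, then $\BB(\theta,\pi)\le\eps+\theta d\log|A|$.
\end{Lemma}
\begin{proof}
Because $w>0$, the map (\ref{BP}) is smooth on a neighborhood of the probability vectors. Suppose a signal entering a depth-$T$ vertex $x$ changes by $\Delta$. This multiplies the posterior weights by a function of $c_x$ which is $1+O(|\Delta|)$ and is bounded below. By Pinsker's inequality,
\begin{equation}\label{infl}
\mbox{$\mu_o$ changes by at most }C|\Delta|\sqrt{I_{\rm post}(c_o;c_x)},
\end{equation}
where $C$ does not depend on $T$.

{\em Step 1: the messages are determined by the colored tree.}
By the fixed point property the tree models for different $T$ are consistent. So they extend to a system $(\mu_h)$ on the infinite branch satisfying (\ref{BP}). Given the colors, observations and presence indicators to depth $T$, the signals are independent. By (\ref{infl}) and the Efron--Stein inequality, the conditional variance of $\mu_o$ has mean at most $C\chi_T$, which tends to $0$. Thus $\mu_o$ is a measurable function of the decorated branch; in the language of \cite{ABan}, the recursion is endogenous.

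Apply this function at every half-edge $h$ of the whole tree, and call the result $\mu^*_h$. These vectors satisfy (\ref{BP}).

{\em Step 2: noisy trajectories.}
Fix $T$ and a large integer $J$. Let $[\cdot]$ denote rounding to the lattice $J^{-2}\mathbb Z^A$. Let the $\xi_h$ be independent and uniform on $J^{-2}\{-J,\ldots,J\}^A$. Put $X^0_h=[\mu^*_h]+\xi_h$, and obtain $X^{s+1}_h$ by applying (\ref{BP}) to the $X^s_{g'}$ and rounding. The trajectory $X_h=(X^0_h,\ldots,X^T_h)$ takes finitely many values. Taylor expansion gives
\[ X^T_o=\mu^*_o+\sum_h\Gamma_h\xi_h+O_T(J^{-2}), \]
where $h$ runs over the signals and $\Gamma_h$ is the corresponding derivative. The $\xi_h$ are centered and independent of the $\Gamma_h$, and $\Ex\sum_h|\Gamma_h|^2\le C\chi_T$ by (\ref{infl}). So $\zeta=[\mu^*_o]-X^T_o$ satisfies $\Ex|\zeta|\le(C\sqrt{\chi_T}+o(1))/J$ as $J\to\infty$.

For an integer-valued variable $Y$ and $s>0$, comparison with the law proportional to $\exp(-(|i|-J)_+/(sJ))$ gives
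\[ H(Y)\le\log(2J+1+2sJ)+\Ex(|Y|-J)_+/(sJ). \]
Apply this to each coordinate of $J^2(X^0_o-X^T_o)=J^2(\xi_o+\zeta)$, and optimize over $s$. We obtain
\begin{equation}\label{close}
H(X^0_o|X^T_o)\le H(\xi_o)+C\chi_T^{1/4}+o(1)\quad\mbox{as }J\to\infty .
\end{equation}

We need two more estimates. The trajectory $X_h$ is a function of independent noise and of the depth-$T$ data behind $h$. The data on the two sides of an edge have joint density $\sum_{a,b}w(a,b)\mu^*_h(a)\mu^*_{h'}(b)$ with respect to the product of their laws. Hence
\begin{equation}\label{edge}
I(X_h;X_{h'})\le\EE(\pi).
\end{equation}
Next define the {\em input} at $h$ to be the presence indicator of its edge, together with $X_{h'}$ if the edge is present. Let $\VV'$ be the relative entropy of the joint law of $y_v$ and the $d$ inputs at $v$, with respect to the product of their $d+1$ marginal laws. With $\mu^*_{h'}$ in place of $X_{h'}$, this quantity would be $\VV(\theta,\pi)$. Since $X^0_{h'}\to\mu^*_{h'}$, lower semicontinuity gives
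\begin{equation}\label{vertex}
\liminf_{J\to\infty}\VV'\ge\VV(\theta,\pi).
\end{equation}

{\em Step 3: back to a finite graph.}
The finite-valued variable $[\mu^*_h]$ agrees with a function of a finite view, except with arbitrarily small probability. Using this function, carry out Step 2 on the colored graphs provided by (\ref{soft}), with independent pins, presence indicators and noise. Define a new coloring $\tau$ as follows. A vertex records $y_v$. A half-edge $h$ records the presence indicator of its edge, together with $(X_h,X_{h'})$ if the edge is present. The star and edge frequencies of $\tau$ converge. Their limits can be made arbitrarily close to the laws $S$ and $E$ given by Step 2 on the tree.

The coloring $\tau$ determines the marks. Given the originally colored graph, it also determines the pins, the presence indicators and the noise on present edges. So
\[ H(\mbox{matching},\tau)\ge\log|\GG|+N\big(H(\lambda)-\eps+H_2(\theta)+\tfrac d2H_2(t)+tdH(\xi_o)\big)-o(N). \]
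On the other hand, the observation and inputs at a vertex determine $X^1_h,\ldots,X^T_h$ for each of its half-edges. Therefore
\begin{eqnarray*}
H(S)&\le&H(y_v)+dH_2(t)+tdH(X_o)-\VV'+tdH(X^0_o|X^T_o),\\
I(E)&=&H_2(t)+t\big(2H(X_o)-I(X_h;X_{h'})\big).
\end{eqnarray*}
Also $H(y_v)\le H(\lambda)+H_2(\theta)+\theta d\log|A|$. Substituting into (\ref{star}),
\[ \VV'-\tfrac{td}2I(X_h;X_{h'})\le\eps+\theta d\log|A|+td\big(H(X^0_o|X^T_o)-H(\xi_o)\big). \]
Use (\ref{close}), (\ref{edge}) and (\ref{vertex}). Let $J\to\infty$ and then $T\to\infty$.
\end{proof}

\subsection{Completing the proof of Proposition \ref{P:conv}}\label{sec:end}
Take $t=1-\eps$, and choose $\theta_0$ with $\theta_0d\log|A|\le\eps$. Sample the planted model, replace the observations by the marks, and match the free half-edges uniformly. Let $\tilde P$ be the law of the resulting marked graph. The same operation turns $Q_\theta$ into $Q$. So (\ref{KLF}) and Lemmas \ref{L:ASS} and \ref{L:bethe} give
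\[ \KL(\tilde P\|Q)\le2\eps N+o(N), \]
now along all even $N$.

Read the spins from the planted colors. The vertex frequencies tend to $\nu$, and all but a fraction $2\eps+o(1)$ of the edges join a color $a$ to $\bar a$. Hence $\Ex_{\tilde P}M/N\ge\nu(f)-C\eps-o(1)$. By (\ref{transport}) and Lemma \ref{L:markov},
\[ \liminf\Ex_QM/N\ge u-C\sqrt\eps, \]
where $C$ depends only on $d$ and $f$. Let $\eps\to0$.

\section{Analogies with the LIS problem}
A double chain is the case $r=2$ of a set that forms a chain in each of $r$ independent squares, and the case $r=1$ is the LIS. Three comparisons seem worth recording.
\begin{itemize}
\item In both cases the normalized maximum has a deterministic limit. For common subtrees, by contrast, Aldous \cite{aldous} conjectured a random limit.
\item In both cases the first moment method suggests the constant $e$, and the true constant is smaller (section \ref{sec:bounds}).
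\item The LIS constant $2$ can be found by exact methods \cite{romik}. Our only formula for $c_0$ is the limit in Proposition \ref{P:double}.
\end{itemize}
We end with a heuristic remark on Open Problem \ref{OP:1}; nothing in it is proved here. A cavity calculation with one step of replica symmetry breaking, using the upper-tail rate function of the LIS \cite{sepp}, suggests that the largest $r$-fold chain has size about $n^{1/(r+1)}$ times
\[ \inf_{s>0}\frac{e^s-e^{-rs}}s . \]
This equals $2$ for $r=1$ and $2.524\ldots$ for $r=2$. The calculation appears to be stable for large $r$ but not for $r=2$. So we expect the formula to be exact for large $r$, and $c_0$ to be a little below $2.524$.

\begin{thebibliography}{99}

\bibitem{AC}
D. Achlioptas and A. Coja-Oghlan.
Algorithmic barriers from phase transitions.
In {\em Proc. 49th IEEE Symposium on Foundations of Computer Science}, 793--802, 2008.

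\bibitem{ASS}
M. Aizenman, R. Sims and S. L. Starr.
Extended variational principle for the Sherrington--Kirkpatrick spin-glass model.
{\em Phys. Rev. B}, 68:214403, 2003.

\bibitem{aldous-OP}
D. J. Aldous.
Some open problems, May 2003.
\texttt{www.stat.berkeley.edu/$\sim$aldous/Research/OP/problems\_old.pdf}.

\bibitem{aldous}
D. J. Aldous.
On the largest common subtree of random leaf-labeled binary trees.
{\em SIAM J. Discrete Math.}, 36:299--314, 2022.

\bibitem{ABan}
D. J. Aldous and A. Bandyopadhyay.
A survey of max-type recursive distributional equations.
{\em Ann. Appl. Probab.}, 15:1047--1110, 2005.

\bibitem{AB}
D. J. Aldous and G. Brightwell.
A problem concerning 2-dimensional random posets. Notes.
\texttt{www.stat.berkeley.edu/$\sim$aldous/Research/OP/substructures\_posets.pdf}.

\bibitem{AS}
N. Alon and J. H. Spencer.
{\em The Probabilistic Method}. Wiley, fourth edition, 2016.

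\bibitem{BBS}
\'A. Backhausz, C. Bordenave and B. Szegedy.
Typicality and entropy of processes on infinite trees.
arXiv:2102.02653.

\bibitem{BSz}
\'A. Backhausz and B. Szegedy.
On large-girth regular graphs and random processes on trees.
{\em Random Structures Algorithms}, 53:389--416, 2018.

\bibitem{BGT}
M. Bayati, D. Gamarnik and P. Tetali.
Combinatorial approach to the interpolation method and scaling limits in sparse random graphs.
{\em Ann. Probab.}, 41:4080--4115, 2013.

\bibitem{BC}
C. Bordenave and P. Caputo.
Large deviations of empirical neighborhood distribution in sparse random graphs.
{\em Probab. Theory Related Fields}, 163:149--222, 2015.

\bibitem{bowen}
L. Bowen.
A measure-conjugacy invariant for free group actions.
{\em Ann. of Math.}, 171:1387--1400, 2010.

\bibitem{BS}
T. Budzinski and D. S\'enizergues.
Maximum agreement subtrees and H\"older homeomorphisms between Brownian trees.
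arXiv:2304.00905.

\bibitem{CKPZ}
A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a.
Information-theoretic thresholds from the cavity method.
{\em Adv. Math.}, 333:694--795, 2018.

\bibitem{EGR}
M. Earnest, A. Godbole and Y. Rudoy.
On the longest common pattern contained in two or more random permutations.
arXiv:1402.0137.

\bibitem{gallai}
T. Gallai.
Transitiv orientierbare Graphen.
{\em Acta Math. Acad. Sci. Hungar.}, 18:25--66, 1967.

\bibitem{HLS}
H. Hatami, L. Lov\'asz and B. Szegedy.
Limits of locally--globally convergent graph sequences.
{\em Geom. Funct. Anal.}, 24:269--296, 2014.

\bibitem{khezeli}
A. Khezeli.
An improved lower bound on the largest common subtree of random leaf-labeled binary trees.
arXiv:2208.05148.

\bibitem{marton}
K. Marton.
A simple proof of the blowing-up lemma.
{\em IEEE Trans. Inform. Theory}, 32:445--446, 1986.

\bibitem{montanari}
A. Montanari.
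Estimating random variables from random sparse observations.
{\em European Trans. Telecommunications}, 19:385--403, 2008.

\bibitem{romik}
D. Romik.
{\em The Surprising Mathematics of Longest Increasing Subsequences}.
Cambridge University Press, 2015.

\bibitem{sepp}
T. Sepp\"al\"ainen.
Large deviations for increasing sequences on the plane.
{\em Probab. Theory Related Fields}, 112:221--244, 1998.

\end{thebibliography}

\end{document}
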